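\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}

\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathcal F}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Nm}{Nm}

\begin{document}

\title{\'Etale maps from cylinders and the Jacobian problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if $X$ is a smooth affine variety of dimension $m$ with trivial
tangent bundle, then $X\times\C^{12}$ admits an \'etale morphism to
$\C^{m+12}$, however large $m$ may be. The result holds in families and with
interpolation. For curves, two extra variables suffice and one does not.
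In particular, every polynomial in $m$ variables without critical points is a
component of a Keller map in $m+12$ variables, and every entire map with
Jacobian one becomes a limit of Keller maps when thirteen variables are added.
The proof uses Alp\"oge's counterexample to the Jacobian conjecture to build an
algebraic substitute for families of Fatou--Bieberbach maps.
\end{abstract}

\maketitle

\section{Introduction}

It is an old problem to decide which complex manifolds admit a local
biholomorphism to $\C^m$. Gunning and Narasimhan showed that all open Riemann
surfaces do \cite{GN}. A parallelizable Stein manifold of dimension $m$ immerses
in $\C^{m+1}$ by Gromov and Eliashberg \cite{GE} and submerses to $\C^{m-1}$ by
Forstneri\v c \cite{F}; see \cite{Stein} for recent work on the equidimensional
case. The algebraic local biholomorphisms, or \'etale morphisms, were long
expected to be far scarcer. The Jacobian conjecture asserted that every
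{\it Keller map}, that is, every polynomial map $\C^n\to\C^n$ with nonzero
constant Jacobian determinant, is an automorphism. In this direction Nollet and
Xavier \cite{NX} proved that an \'etale morphism to $\C^n$, $n\geq2$, is injective
when the nonempty pre-images of lines are connected rational curves. Xavier later
raised the opposite possibility that Keller maps approximate the entire maps of
constant Jacobian \cite[\S10]{X}. In July 2026 Alp\"oge found a non-injective
Keller map of $\C^3$ \cite{A}, and further families of examples followed (see
\cite{E,Gao}).

Our aim here is a general existence theorem for \'etale morphisms. A variety which
is \'etale over $\C^m$ has trivial tangent bundle, but the converse fails already
for affine curves. We show that the tangent bundle is the only obstruction once a
{\it fixed} number of variables is added, the same number for all smooth affine
varieties of all dimensions.

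Varieties are complex, and maps, functions and bundles are algebraic unless we
say otherwise. For a smooth morphism $\pi:X\to S$ we write $T_\pi=\ker d\pi$. A
{\it frame} of a vector bundle is a family of sections which is a basis at every
point.

\begin{thm}\label{main}
Let $\pi:X\to S$ be a smooth morphism of smooth affine varieties and let
$\phi_1,\dots,\phi_m$ be a frame of $T_\pi^*$. Let $Z\subset X$ be a closed
subset, possibly empty, and $f:X\to\C^m$ a morphism with $df_j=\phi_j$ on
$T_\pi|_Z$ for all $j$. Then there is a morphism
$F:X\times\C^{12}\to\C^{m+12}$ such that
$$(\pi,F):X\times\C^{12}\to S\times\C^{m+12}$$
is \'etale and $F(x,0)=(f(x),0)$ for $x\in Z$.
\end{thm}

Extra variables are necessary. For a curve two of them are enough (Example
\ref{curves}) and one is in general not (Example \ref{belyi}), so the best
constant in Theorem \ref{main} lies between $2$ and $12$; we do not know its
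value. The proof has three parts. Using Alp\"oge's map, we lower the fiber
dimension of a submersion by one at the price of two new variables. To keep the
total price bounded, we construct a map $X\times\C^2\to\C^m$ whose critical locus
has a special shape. Finally we avoid that locus by a family, parametrized by
$X$, of Keller maps in eight variables. This family is a composite of many steps,
and the main point is that all the steps can use the same eight variables.

When $S$ is a point and $Z$ is empty we obtain:

\begin{corollary}\label{parallel}
For a smooth affine variety $X$ of dimension $m$, the following are equivalent.
\begin{enumerate}
\item[(1)] The tangent bundle of $X$ is trivial.
\item[(2)] There is an \'etale morphism $X\times\C^{12}\to\C^{m+12}$.
\end{enumerate}
\end{corollary}
\noindent Here (2) makes $TX$ stably trivial, hence trivial by Suslin's theorem
(Fact \ref{modules}(c)).

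The freedom to choose $S$ and $Z$ lets us prescribe large parts of a Keller map:

\begin{corollary}\label{complete}
\begin{enumerate}
\item[(a)] Any polynomials $g_1,\dots,g_k$ on $\C^m$ with everywhere independent
differentials are the first $k$ components of a Keller map of $\C^{m+12}$.
\item[(b)] Let $h:Y\to\C^m$ be an immersion of a smooth affine variety, with
normal bundle $N$. Then $(h,0)$ extends from the zero section to an \'etale
morphism $N\times\C^{12}\to\C^{m+12}$. For $Y=\C^k$ this is a Keller map.
\end{enumerate}
\end{corollary}

\begin{proof}
Vector bundles on affine space are trivial (Fact \ref{modules}(a)). This gives
the last assertion of (b), and it gives (a) on taking $\pi=(g_1,\dots,g_k)$. For
(b), split $h^*T\C^m=TY\oplus N$, let $X=N$, let $Z$ be the zero section and put
$f(y,\nu)=h(y)+\nu$. Since $X$ is affine, $TX$ is isomorphic to the pull-back of
$TY\oplus N$, so $T^*X$ has a frame. Along $Z$ it differs from $df$ by an
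invertible matrix, which we pull back to $X$ to correct the frame.
\end{proof}

\noindent The polynomial $x+x^2y$ illustrates (a): it belongs to a Keller map in
three variables but to none in two \cite{E}.

In contrast with the criterion of \cite{NX}, the pre-image of a linear space
under a Keller map is subject to no restriction beyond the obvious one:

\begin{corollary}\label{preimage}
Let $Y\subset\C^k\times\C^l$ be a smooth closed subset, not necessarily connected,
which is \'etale over $\C^k$. Then there is a Keller map $F$ of $\C^{k+l+20}$,
preserving the first $k$ coordinates, with $F^{-1}(\C^k\times0)=Y\times0$. In
particular, every affine curve \'etale over $\C$ is the pre-image of a line under
a Keller map of $\C^{24}$.
\end{corollary}

\begin{proof}
Let $\pi$ be the projection to $\C^k$ and $y_1,\dots,y_l$ the other coordinates.
The conormal bundle of $Y$ maps isomorphically to $T_\pi^*|_Y$, so there are
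polynomials $f_j$ vanishing on $Y$ with $df_j=dy_j$ on $T_\pi|_Y$. Theorem
\ref{main} gives a Keller map $(\pi,F_1)$ of $\C^{k+l+12}$ with $F_1=0$ on
$Y\times0$. Being smooth of dimension $k$, the set $F_1^{-1}(0)$ is the disjoint
union of $Y\times0$ and a closed set $Y'$. Let $t$ be a polynomial equal to $0$ on
$Y\times0$ and to $1$ on $Y'$. Proposition \ref{avoid} below, with $X$ a point,
gives a Keller map $\psi$ of $\C^8$ which fixes $0$ and omits a point $b$. Then
$F=(\pi,F_1,t^{-1}\psi(tv)-tb)$, with $v\in\C^8$, is a Keller map. Its last
component is an invertible linear function of $v$ over $Y\times0$ and has no zero
over $Y'$. For curves we may take $l=3$.
\end{proof}

Finally, interpolation along a closed set which runs off to infinity yields
approximation. For $\det df=1$, the next result solves Xavier's problem for
$f\times\mathrm{id}_{\C^{13}}$. We do not settle the problem without extra
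variables.

\begin{corollary}\label{approx}
Let $f:\Omega\to\C^m$ be a local biholomorphism on a convex domain
$\Omega\subset\C^m$. Then the map
$$(x,y)\mapsto\big(f(x),\ y_1/\det df(x),\ y_2,\dots,y_{13}\big)$$
is a locally uniform limit on $\Omega\times\C^{13}$ of Keller maps with Jacobian
one.
\end{corollary}

\begin{proof}
We use two standard remarks. First, over any commutative ring, a matrix of
determinant one whose leading principal minors are units is a product of
elementary matrices (Gaussian elimination and Whitehead's lemma). Second, a
holomorphic map $M$ from a convex domain to $SL_r(\C)$ is a locally uniform limit
of polynomial maps to $SL_r(\C)$. Indeed, with $0$ in the domain, write
$M(x)=M(0)\prod M(t_ix)^{-1}M(t_{i+1}x)$ for a fine subdivision of $[0,1]$, apply
the first remark near a given compact convex set, and approximate the entries of
the elementary factors.

Fix a convex domain $\Omega'\Subset\Omega$. Near $\overline{\Omega'}$ approximate
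$f$ by a polynomial map $g$ and $df\cdot\diag(1,\dots,1,1/\det df)$ by
$M\in SL_m(\C[x])$. The product $\delta$ of the leading principal minors of
$M^{-1}dg$ then has no zero in $\Omega'$, and it is divisible by $J=\det dg$. Let
$Z=\{t\delta(x)=1\}\subset\C^{m+1}$ and let $\kappa$ be a polynomial equal to
$1/(\delta J)$ on $Z$. Along $Z$, the Jacobian matrix of
$(g,\kappa\cdot(t\delta-1))$ is block lower triangular with diagonal blocks $dg$
and $1/J$. By the first remark it is $\diag(M,1)$ times a product of elementary
matrices, so it lifts to $SL_{m+1}(\C[x,t])$. Taking the rows of the lift as a
frame, we get from Theorem \ref{main} a Keller map $F$ of $\C^{m+13}$ with
$F(x,1/\delta(x),0)=(g(x),0)$. Scale its last component to make the Jacobian one.

Let $\mathcal K$ be the closure of the Keller maps with Jacobian one among
holomorphic maps on $\Omega'\times\C^{13}$. It is stable under conjugation by
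$(x,y)\mapsto(x,\epsilon y)$. By the second remark it is also stable under
precomposition with $(x,y)\mapsto(x,L(x)y+b(x))$, for holomorphic $L,b$ with
$\det L=1$. Translating $y_1$ by $1/\delta$, we find $G\in\mathcal K$ with
$G(x,0)=(g(x),0)$. Conjugating and letting $\epsilon\to0$, we find in
$\mathcal K$ a map $(g(x),L(x)y)$ with $J\det L=1$, and hence also the map
$(g(x),y_1/J(x),y_2,\dots,y_{13})$. Now let $g$ tend to $f$.
\end{proof}

Section two reduces Theorem \ref{main} to the avoidance statement and contains the
examples, among them a counterexample to the connectedness conjecture of
\cite[Remark 2.3]{NX}. The avoidance statement is proved in section three.

\section{The construction and examples}

We begin with three known results on projective modules.

\begin{fact}\label{modules}
Let $X$ be a smooth affine variety.
\begin{enumerate}
\item[(a)] {\rm(Lindel \cite{L}; Quillen and Suslin when $X$ is a point)} Every
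vector bundle on $X\times\C^k$ is isomorphic to the pull-back of its restriction
to $X\times0$.
\item[(b)] {\rm(Swan and Towber \cite{ST})} If $a,b,c\in\OO(X)$ have no common
zero, then $(a^2,b,c)$ is a row of an invertible matrix. In particular its kernel
is a trivial bundle.
\item[(c)] {\rm(Suslin \cite{S})} A stably trivial bundle of rank $\dim X$ on $X$
is trivial.
\end{enumerate}
\end{fact}

The first lemma is an algebraic form of the Gromov--Eliashberg elimination of
singularities \cite{GE}, \cite[2.1.5]{G}, combined with Gromov's method for
underdetermined linear equations \cite[2.3.8]{G}. We include a proof of the
version we need.

\begin{lemma}\label{immersion}
Let $X$ be a smooth affine variety, $\FF\subset TX$ a subbundle of rank $m\geq1$
and $\phi_1,\dots,\phi_m$ a frame of $\FF^*$. Let $Z\subset X$ be closed with
ideal $I$, let $f_1,\dots,f_m$ be functions with $df_j=\phi_j$ on $\FF|_Z$, and put
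$f_0=-(f_1+\dots+f_m)$. Then there are functions $h_j\in f_j+I^2$, $0\leq j\leq m$,
whose differentials span $\FF^*$ at every point.
\end{lemma}

\begin{proof}
All differentials are restricted to $\FF$. Consider systems
$(\omega_0,\dots,\omega_m)$ of sections which span $\FF^*$ everywhere and equal
$(df_0,\dots,df_m)$ at the points of $Z$; one such is
$(-\sum\phi_j,\phi_1,\dots,\phi_m)$. Let $n_0,\dots,n_m$ be the signed maximal
minors of a system, so that $\sum n_j\omega_j=0$ and the forms other than
$\omega_j$ are a basis exactly where $n_j\neq0$. The $n_j$ have no common zero,
and none has a zero on $Z$. For any function $a$, the operation
\begin{equation}\label{move}
\omega_j\mapsto\omega_j+d(n_j^2a)
\end{equation}
does not change $n_j$ and changes nothing at points where $n_j=0$. It therefore
preserves the spanning property. For $a\in I^2$ it also preserves the condition
along $Z$, and the property $\omega_j\in d(f_j+I^2)$ when that holds. So it is
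enough to show, for a fixed $i$, that after such operations $\omega_i$ can be
replaced by an element of $d(f_i+I^2)$.

Call a smooth holomorphic arc {\it bad} if its tangent vectors lie in $\FF$ and are
annihilated by all $\omega_j$ with $j\neq i$. Bad arcs lie in $\{n_i=0\}$, hence
miss $Z$. Fix $j\neq i$. On $U=\{n_j\neq0\}-Z$ let $D$ be the section of $\FF$ with
$\omega_i(D)=1$ and $\omega_l(D)=0$ for $l\neq i,j$. After (\ref{move}), a bad arc
through $x\in U$ is an integral curve of $D$, and so
$$D^r(\omega_j(D))(x)+D^{r+1}(n_j^2a)(x)=0,\qquad 0\leq r\leq\dim X.$$
Let $a$ range over a finite dimensional subspace of $I^2$ which realizes all jets
of order $\dim X+1$ at every point outside $Z$. For each $x\in U$ the equations
above are $\dim X+1$ independent affine conditions on $a$, so a general $a$
satisfies them at no point of $U$. With this choice, every bad arc lies in
$\{n_j=0\}$, where the forms have not changed, and was therefore bad before. Do
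this for each $j\neq i$ in turn. All the minors vanish along a surviving bad arc,
so there is none.

Now choose $b_j$ with $\sum b_jn_j=1$. The system identifies $\FF$ with the kernel
of the row $(n_0,\dots,n_m)$, so $\FF$ has a section $V$ with
$\omega_j(V)=\delta_{ij}-n_ib_j$ for all $j$. An integral curve of $V$ inside
$\{n_i=0\}$ would be bad. Hence the functions $V^r(n_i)$, $r\geq0$, have no common
zero. In the ring of differential operators on $X$, the right ideal generated by
$V$ and $n_i$ contains, with any function $u$, the function
$V(u)=V\circ u-u\circ V$. Thus $1=V\circ L+n_iL'$ for some differential operators
$L,L'$. Let $k$ be the order of $L$. Since $n_i$ has no zero on $Z$, there is
$c\in I^{k+2}$ with $c\equiv1-V(f_i)\pmod{n_i}$. Then $h_i=f_i+L(c)$ lies in
$f_i+I^2$ and $V(h_i)\equiv1\pmod{n_i}$. Where $n_i=0$, the vector $V$ spans the
common kernel of the $\omega_j$ with $j\neq i$. So $dh_i$ can replace $\omega_i$.
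\end{proof}

The failure of the Jacobian conjecture enters through the next lemma. Alp\"oge's
map $A=(A_1,A_2,A_3)$ is given by
\begin{align*}
A_1&=(1+xy)^3z+y^2(1+xy)(4+3xy),\\
A_2&=y+3x(1+xy)^2z+3xy^2(4+3xy),\\
A_3&=2x-3x^2y-x^3z
\end{align*}
and has Jacobian determinant $-2$ \cite{A,E,Gao}. Write
$\PP^2_*=\PP^2-\{[0:0:1]\}$; this is the total space of $\OO(1)$ over $\PP^1$.

\begin{lemma}\label{threefold}
There is a torsor $W\to\PP^2_*$ under the line bundle $\OO(-3)$ which admits an
\'etale morphism $W\to\C^3$.
\end{lemma}

\begin{proof}
Let $W=\{A_3=c^2-c\}\subset\C^4$. The map $(A_1,A_2,c):W\to\C^3$ is a base change
of $A$, hence \'etale. Substituting $u=3y+xz$ gives $W\cong D\times\C$, where
$$D=\{c^2-c=2x-x^2u\}=\{(c+2x)(c-1-2x)=-x^2(u+4)\}.$$
Removing one or the other of the two lines in $D\cap\{x=0\}$ leaves a plane, with
coordinates $x$ and $(c+2x)/x^2$, respectively $x$ and $(c-1-2x)/x^2$. The second
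coordinates differ by a function of $x$, so $D$ is a $\mathbb G_a$-torsor over the
line with doubled origin. So is $D'=\{xv=c^2-c\}$, by means of $c/x$ and
$(c-1)/x$. Since $D$ and $D'$ are affine, their fiber product is a trivial torsor
over each, and $W\cong D'\times\C$. This is Danielewski's trick \cite{Da}.

The surface $D'$ is the variety of idempotent $2\times2$ matrices of rank one.
Taking the image makes it a torsor over $\PP^1$ under $\OO(-2)$. Hence $W$ is a
torsor under the middle term of an exact sequence
$$0\to\OO(-3)\to\OO(-2)\oplus\OO\to\OO(1)\to0$$
(compare \cite{Du}). Its quotient by $\OO(-3)$ is a torsor under $\OO(1)$, which is
isomorphic to $\PP^2_*$ because $H^1(\PP^1,\OO(1))=0$.
\end{proof}

We can now trade fiber dimensions for new variables. To a point of an immersed
plane curve we attach the lines through it other than the tangent. They form an
affine line in the dual plane, and these affine lines sweep the dual plane without
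ramification. This is a projective version of the tangent sweeps which underlie
Alp\"oge's example (see \cite{Gao,Sp}).

\begin{lemma}\label{trade}
Let $g:E\to B$ be a smooth morphism of smooth affine varieties with $T_g$ trivial
of rank $d$. Let $Z\subset E$ be a closed subset whose Zariski tangent spaces meet
$T_g$ only in $0$. Then there is $G:E\times\C^{2d}\to\C^{3d}$, vanishing on
$Z\times0$, such that $(g,G):E\times\C^{2d}\to B\times\C^{3d}$ is \'etale.
\end{lemma}

\begin{proof}
Assume $d\geq1$ and let $V$ be a member of a frame of $T_g$. The functions $V(u)$
with $u|_Z=0$ have no common zero on $Z$, so there is a function $f$ with $f=0$
and $V(f)=1$ on $Z$. Lemma \ref{immersion} for $\FF=\langle V\rangle$ gives
$h=(h_0,h_1)$ such that $Vh$ has no zero, while $h=0$ and $Vh=(-1,1)$ on $Z$. Put
$\beta=(-Vh_1,Vh_0)$ and choose $\alpha$ with $\alpha\cdot Vh=1$. After adding a
multiple of $\beta$ we have $\alpha=(0,1)$ on $Z$. With $\lambda=\alpha+s\beta$
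define
$$v=(\lambda_0,\lambda_1,\lambda\cdot h),\qquad\gamma=[v]:E\times\C\to\PP^2_*.$$
In the matrix with columns $v,\partial_sv,Vv$, subtract from the last row $h_0$
times the first and $h_1$ times the second. The last row becomes $(0,0,1)$, so the
determinant is $\det(\lambda,\beta)=1$. Thus $d\gamma$ is an isomorphism on
$\langle V,\partial_s\rangle$. It follows that $(g,\gamma)$ is smooth and that
$T_{(g,\gamma)}$ is isomorphic to the pull-back of $T_g/\langle V\rangle$, which is
trivial of rank $d-1$.

The line bundle $\gamma^*\OO(1)$ is trivial and $E\times\C$ is affine, so the torsor
$\gamma^*W$ is isomorphic to $E\times\C^2$. This gives a lift
$\Gamma:E\times\C^2\to W$ of $\gamma$. Since $\gamma$ is constant on $Z\times0$, we
may translate the last coordinate by a function on $E$ to make $\Gamma$ constant on
$Z\times0$. Let $G_1$ be the composite of $\Gamma$ with the \'etale map $W\to\C^3$,
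translated so as to vanish on $Z\times0$. As $(g,\Gamma)$ is a base change of
$(g,\gamma)$, the map $(g,G_1):E\times\C^2\to B\times\C^3$ and the set $Z\times0$
satisfy the hypotheses with $d-1$ in place of $d$. We conclude by induction.
\end{proof}

\begin{example}\label{curves}
Let $C$ be a smooth affine curve with trivial tangent bundle. Lemma \ref{trade},
with $B$ a point, gives an \'etale morphism $C\times\C^2\to\C^3$.
\end{example}

\begin{remark}
Applied directly to a variety of dimension $m$, Lemma \ref{trade} uses $2m$
variables. To get a bound independent of $m$ we must first produce a submersion
with fibers of bounded dimension. In the holomorphic category Forstneri\v c
constructs submersions by precomposing with Fatou--Bieberbach maps which avoid the
critical locus \cite{F}. The following proposition plays that role here.
\end{remark}

\begin{prop}\label{avoid}
Let $X$ be a smooth affine variety and $R=\OO(X)$. Let $q\in R[w]$ and
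$p\in R[w,z]$ satisfy $q(0)=1$ and $p(w,0)=1$, and put
$\Sigma=\{q=p=0\}\subset X\times\C^2$. Then there is an \'etale morphism
$\psi:X\times\C^8\to X\times\C^8$ over $X$ which fixes $X\times0$ and whose image
misses $\Sigma\times\C^6$.
\end{prop}

\vskip10pt\noindent{\bf Proof of Theorem \ref{main}}
\vskip5pt
We may assume $m\geq1$. Lemma \ref{immersion} for $\FF=T_\pi$ gives
$h=(h_0,\dots,h_m)$, an immersion on each fiber of $\pi$, with $h_j=f_j$ and
$dh_j=df_j$ along $Z$. Let $n_j$ be the signed minors of $dh$ on $T_\pi$ and
choose $a_j$ with $\sum a_jn_j^3=1$.

We first deform $h$ through immersions, in a direction which is initially
transverse. Let $w$ be a new variable. For $j=0,\dots,m$ in turn, add to the $j$th
component $wa_j$ times the square of the $j$th minor of the map obtained so far.
For fixed $w$ each step is of the form (\ref{move}), so the resulting map
$H:X\times\C\to\C^{m+1}$ is an immersion on the fibers of $\pi$ for every $w$. Let
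$N_j(x,w)$ be its signed minors and put $J=\sum N_j\,\partial_wH_j$. At $w=0$ we
have $H=h$ and $\partial_wH_j=a_jn_j^2$, so $J=1$ there. From now on $dH_j$ denotes
the differential on $T_\pi\oplus\langle\partial_w\rangle$. Then

\vskip8pt
\noindent (i) where $J\neq0$, the forms $dH_0,\dots,dH_m$ are independent;

\vskip4pt
\noindent (ii) where $J=0$, the only relation among them, up to a factor, is
$\sum N_j\,dH_j=0$.
\vskip8pt

On $\Delta=\{J=N_0=0\}$ the functions $w^2N_1,\dots,w^2N_m$ have no common zero. We
can therefore choose $K_j=H_{j-1}+w^2\mu_j(x,w)$ for $1\leq j\leq m$ so that
$\sum_{j\geq1}N_jK_j=1$ on $\Delta$. With a second new variable $z$, define
$$g:X\times\C^2\to\C^m,\qquad g_j=H_j+zK_j\quad(1\leq j\leq m).$$
Let $\Lambda\subset X\times\C\times\PP^1$ be the closed set of points
$(x,w,[z_0:z_1])$ at which the equations
$$\sum\lambda_j(z_0\,dH_j+z_1\,dK_j)=0,\qquad\sum\lambda_jK_j=0$$
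have a solution $0\neq\lambda\in\C^m$. Its finite part, where $z=z_1/z_0$, is the
critical locus of $(\pi,g)$.

We claim that $\Lambda$ misses both $\{w=0\}$ and $\{z_1=0\}$. At $w=0$ we have
$dK_j=dH_{j-1}$, and the forms $z_0\,dH_j+z_1\,dH_{j-1}$ are independent by (i).
At $z_1=0$, (i), (ii) and the first equation force $(x,w)\in\Delta$ and make
$\lambda$ a multiple of $(N_1,\dots,N_m)$, so the second equation fails. This
proves the claim. Since $\PP^1$ is complete, the projection of $\Lambda$ to
$X\times\C$ is closed. The Nullstellensatz now gives $q\in\OO(X)[w]$ with $q(0)=1$
and $p\in\OO(X)[w,z]$ with $p(w,0)=1$, both vanishing on the critical locus.

Take $\psi$ from Proposition \ref{avoid}. The composite
$$\tilde g=\big((\pi,g)\times\mathrm{id}_{\C^6}\big)\circ\psi:
X\times\C^8\to S\times\C^{m+6}$$
is smooth, with two dimensional fibers, and its first component is $\pi$. Along
$X\times0$ we have $dg_j=dH_j+K_j\,dz$, so by (i) the forms $dH_0$ and $dz$
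trivialize the kernel of $d(\pi,g)$ there. Since $\psi$ is \'etale and fixes
$X\times0$, the bundle $T_{\tilde g}$ is trivial on $X\times0$, hence trivial by
Fact \ref{modules}(a). The restriction of $\tilde g$ to $X\times0$ is
$(\pi,h_1,\dots,h_m,0)$. At the points of $Z$ it is an immersion and equals
$(\pi,f,0)$. Thus Lemma \ref{trade} applies to $\tilde g$ and $Z\times0$, with
$d=2$. It gives an \'etale morphism
$(\tilde g,G):X\times\C^{12}\to S\times\C^{m+12}$ with the required properties.
\hfill\qed

\vskip10pt

\begin{example}\label{belyi}
One extra variable is not enough. Let $\overline C$ be an elliptic curve with
transcendental $j$-invariant, $C=\overline C-\{o\}$, and $V\neq0$ an invariant
vector field. Suppose that $(p,q):C\times\C\to\C^2$ is \'etale, and let $s$ be the
coordinate on $\C$. One component, say $p$, has degree $d\geq1$ in $s$, with leading
coefficient $a\in\OO(C)$. The units of $C$ are constant, so we may assume that the
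derivation $\partial=p_sV-V(p)\partial_s$ satisfies $\partial q=1$.

Adjoin a root $\kappa=a^{1/d}$ to $\C(C)$ to get a field $L$. In $L((1/s))$ put
$u=p^{1/d}=\kappa s+\cdots$ and expand $q=\sum c_ju^j$ with $c_j\in L$. Since
$\partial u=0$, we have $p_s\sum V(c_j)u^j=1$, and comparing leading terms gives
$V(c_{1-d})=1/(d\kappa)$. Thus $\rho=\kappa c_{1-d}$ solves
$$d\cdot V(\rho)=\rho\,V(a)/a+1.$$
Averaging over conjugates, we find a solution $\rho\neq0$ in $\C(C)$. The function
$\beta=\rho^d/a$ satisfies $V(\beta)=\beta/\rho$, so it is not constant. At a point
of $C$ where $\beta\neq0,\infty$, the function $\rho$ is finite because
$\rho^d=a\beta$, and hence $V(\beta)\neq0$. So $\beta:\overline C\to\PP^1$ is
branched only over $0$, $\infty$ and $\beta(o)$. A cover of $\PP^1$ with at most
three branch points is defined over $\overline{\mathbb Q}$ \cite{K}, contrary to
the choice of $\overline C$. Such covers arise in a similar way in work on the plane
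Jacobian conjecture \cite{B}.
\end{example}

\begin{example}\label{connected}
Nollet and Xavier conjectured that a local biholomorphism of $\C^n$ is injective if
all complex lines have connected pre-images \cite[Remark 2.3]{NX}. This fails for
every $n\geq2$, for a reason independent of Theorem \ref{main}. Choose primes
$d_1,\dots,d_{n-1}$ with $d_1=5$ and $d_{i+1}>d_i+2$, and consider the
non-injective local biholomorphism
$$F(x_1,\dots,x_{n-1},w)=\Big(x_1,\dots,x_{n-1},\
e^w+\sum\big(x_i^{d_i}+x_i^{d_i-2}\big)\Big).$$
A line on which all $x_i$ are constant has pre-image $\C$. On any other line let
$t=x_i$ be the last nonconstant $x$-coordinate and put $d=d_i$. The pre-image is
the curve $e^w=\rho(t)$, where $\rho+t^d+t^{d-2}$ has degree less than $d-2$. As
$d$ is prime and $\rho$ is not of the form $-(t-c)^d$, the multiplicities of the
roots of $\rho$ have greatest common divisor $1$. Hence $\rho$ maps the fundamental
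group of $\{\rho\neq0\}$ onto that of $\C-\{0\}$, and the pre-image is connected.
\end{example}

\section{The avoidance proof}

It remains to prove Proposition \ref{avoid}. We are given $q\in R[w]$ and
$p\in R[w,z]$ with $q(0)=p(w,0)=1$. For $Q\in R[w]$ put
$$\Sigma_Q=\{q(w)=0,\ p(w,Q(w)z)=0\}\subset X\times\C^2.$$
This set depends only on $Q$ modulo $q$, and we have $\Sigma_1=\Sigma$ and
$\Sigma_0=\emptyset$. Write $Q\leadsto Q'$ if there is an \'etale morphism
$\psi:X\times\C^8\to X\times\C^8$ over $X$, fixing $X\times0$, such that
$$\psi^{-1}(\Sigma_Q\times\C^6)=\Sigma_{Q'}\times\C^6.$$
Our goal is $1\leadsto0$. The relation is transitive: the pre-image of the cylinder
is again a cylinder, so the last six variables are free for use in the next step.
We will make $Q$ vanish over larger and larger closed subsets of $X$, which pushes
the part of $\Sigma$ above them to infinity.

Each step starts from a birational contraction, which we turn into a submersion by
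means of shears fixing $\Sigma_Q$. Shears of this kind go back to Gromov \cite{G}
and Winkelmann \cite{W}. Call $r\in R[w]$ {\it admissible} for $Q$ if there is
$u\in R[z]$ with $u(0)=0$ such that $r(w+u(z))$ vanishes on $\Sigma_Q$. For
instance, $q$ is always admissible.

\begin{lemma}\label{step}
Let $r_1,r_2$ be admissible for $Q$ and let $a\in R[w]$. If $a,r_1,r_2$ have no
common zero in $X\times\C$, then $Q\leadsto a^2Q$.
\end{lemma}

\begin{proof}
Let $u_i$ correspond to $r_i$. The vector field
$$\xi_i=r_i(w+u_i(z))^2\,\big(\partial_z-u_i'(z)\partial_w\big)$$
is a shear in the coordinates $(w+u_i(z),z)$. Its flow $\theta_i^t$ is therefore an
algebraic family of automorphisms of $X\times\C^2$ over $X$, and it fixes
$\Sigma_Q$ pointwise. Put $\sigma(w,z)=(w,a(w)^2z)$ and define
$\Psi:X\times\C^4\to X\times\C^2$ over $X$ by
$$\Psi(w,z,t_1,t_2)=\theta_2^{t_2}\theta_1^{t_1}\sigma(w,z).$$
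Then $\Psi$ takes $X\times0$ to $X\times0$, and
$\Psi^{-1}(\Sigma_Q)=\sigma^{-1}(\Sigma_Q)\times\C^2=\Sigma_{a^2Q}\times\C^2$.

We check that $\Psi$ is smooth with $T_\Psi$ trivial, taking all differentials
relative to $X$. Multiply $d\Psi$ by the inverse of the differential of
$\theta_2^{t_2}\theta_1^{t_1}$ at $\sigma(w,z)$. The resulting matrix has columns
$$\binom{1}{2aa'z},\qquad\binom{0}{a^2},\qquad\xi_1\circ\sigma,\qquad
(d\theta_1^{t_1})^{-1}\big(\xi_2\circ\theta_1^{t_1}\sigma\big).$$
Subtract $2aa'z$ times the first row from the second, which becomes
$(0,a^2,\rho_1,\rho_2)$. At a point where $a=0$ we have $\sigma=(w,0)$, so
$\rho_1=r_1(w)^2$. If $r_1(w)=0$ as well, then $\xi_1$ vanishes to second order at
$(w,0)$. Its flow fixes that point and has the identity as differential there, so
$\rho_2=r_2(w)^2\neq0$. Hence $a,\rho_1,\rho_2$ have no common zero and $\Psi$ is
smooth. Moreover $T_\Psi$ is isomorphic to the kernel of $(a^2,\rho_1,\rho_2)$,
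which is trivial by Fact \ref{modules}(b).

Apply Lemma \ref{trade} to $\Psi$, with $d=2$ and $Z=X\times0$. It gives an \'etale
morphism $\psi=(\Psi,G):X\times\C^8\to X\times\C^2\times\C^6$ which fixes
$X\times0$ and satisfies
$\psi^{-1}(\Sigma_Q\times\C^6)=\Sigma_{a^2Q}\times\C^6$.
\end{proof}

To use Lemma \ref{step} we need a supply of admissible polynomials.

\begin{lemma}\label{supply}
Let $I\subset R$ be an ideal and $Q\in IR[w]$. Then $Q\leadsto Q'$ for some $Q'$
with the following properties.
\begin{enumerate}
\item[(1)] For every $\tau\in\C$, the polynomial $q(w+\tau)$ is admissible for $Q'$.
\item[(2)] Some $r\in1+IR[w]$ is admissible for $Q'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The polynomial $v=(1-q)/w$ equals $1/w$ on $\{q=0\}$. Lemma \ref{step} with
$r_1=r_2=q$ and $a=v^k$ shows that $Q\leadsto Q'=v^{2k}Q$ for every $k$. Write
$p=1+\sum_{l\geq1}p_l(w)z^l$ and take $k$ so large that
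$$b_l(\zeta)=\zeta^{(2k-1)l}\,p_l(1/\zeta)\,Q(1/\zeta)^l$$
is a polynomial in $\zeta$ for each $l$. Then $b_l\in IR[\zeta]$, and at every point
of $\Sigma_{Q'}$ we have
\begin{equation}\label{relation}
1+\sum b_l(\zeta)(\zeta z)^l=0,\qquad\zeta=1/w.
\end{equation}

Write $q=1+q_1w+\dots+q_dw^d$ with $d\geq1$. On $\{q=0\}$ the number $\zeta=1/w$ is
a root of the monic polynomial $q^*=\zeta^d+q_1\zeta^{d-1}+\dots+q_d$. For
$\beta\in R[\zeta,T]$ let $\Nm\beta\in R[T]$ be the determinant of multiplication by
$\beta$ on the free $R[T]$-module $R[\zeta,T]/(q^*)$. Over each point of $X$ it is
the product of the values of $\beta$ at the roots of $q^*$. Define
$$\nu(T)=\Nm\Big(1+\sum b_l(\zeta)(\zeta T)^l\Big),\qquad
r(T)=\Nm\Big(1+\sum b_l(\zeta)(\zeta T-1)^l\Big).$$
Then $\nu(0)=1$, and $\nu(z)$ vanishes on $\Sigma_{Q'}$ by (\ref{relation}). With
$u(z)=\tau(\nu(z)-1)$ we get $q(w+u(z)+\tau)=q(w)=0$ on $\Sigma_{Q'}$, which proves
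(1). Next, $r\in1+IR[T]$. Since $\zeta(w+z)-1=\zeta z$ when $\zeta=1/w$, equation
(\ref{relation}) shows that $r(w+z)$ vanishes on $\Sigma_{Q'}$. This proves (2).
\end{proof}

Next we stratify $X$. Let $X'\subset X$ be closed and nonempty. Over the function
field of a component of $X'$ the polynomial $q$ is nonzero, so $q(w)$ and
$q(w+\tau)$ are coprime for any $\tau\in\C$ which is not a difference of two roots.
A B\'ezout identity for them holds over a nonempty open subset of $X'$. By
Noetherian induction there are closed sets
$$\emptyset=X_0\subset X_1\subset\dots\subset X_n=X$$
and numbers $\tau_1,\dots,\tau_n$ such that $q(w)$ and $q(w+\tau_i)$ have no common
zero over $X_i-X_{i-1}$. Let $I_i\subset R$ be the ideal of $X_i$.

We show by induction on $i$ that $1\leadsto Q$ for some $Q\in I_iR[w]$. For $i=0$
take $Q=1$. Suppose that $1\leadsto Q$ with $Q\in I_{i-1}R[w]$, and take $Q'$ and
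$r$ from Lemma \ref{supply} with $I=I_{i-1}$. The polynomials $q(w)$,
$q(w+\tau_i)$ and $r(w)$ have no common zero over $X_i$, because $r=1$ over
$X_{i-1}$. By the Nullstellensatz there is an identity
$$1=a(w)+c_1(w)\,q(w+\tau_i)+c_2(w)\,r(w),\qquad a\in I_iR[w]+(q).$$
Lemma \ref{step} now gives $1\leadsto Q\leadsto Q'\leadsto a^2Q'$, and $a^2Q'$ is
congruent modulo $q$ to an element of $I_iR[w]$. This completes the induction.
Since $I_n=0$, we conclude that $1\leadsto0$. Proposition \ref{avoid} follows, and
with it Theorem \ref{main}.
\qed

\begin{thebibliography}{99}

\bibitem{A} L. Alp\"oge, {\it A counterexample to the Jacobian conjecture in
dimension three}, announcement, July 19, 2026.

\bibitem{B} A. Borisov, {\it Frameworks for two-dimensional Keller maps},
Electron. J. Combin. {\bf 27} (2020), no. 3.

\bibitem{Da} W. Danielewski, {\it On a cancellation problem and automorphism groups
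of affine algebraic varieties}, preprint, Warsaw, 1989.

\bibitem{Du} A. Dubouloz, {\it Complements of hyperplane sub-bundles in projective
space bundles over the projective line}, arXiv:1108.6209.

\bibitem{E} A. van den Essen, {\it An elementary way to find a counterexample to the
Jacobian Conjecture}, arXiv:2609.17795.

\bibitem{F} F. Forstneri\v c, {\it Noncritical holomorphic functions on Stein
manifolds}, Acta Math. {\bf 191} (2003), 143--189.

\bibitem{Gao} S. Gao, {\it Counterexamples to the Jacobian conjecture in dimensions
greater than two}, arXiv:2608.00222.

\bibitem{G} M. Gromov, {\it Partial Differential Relations}, Springer, 1986.

\bibitem{GE} M. Gromov and Ya. Eliashberg, {\it Nonsingular mappings of Stein
manifolds}, Funct. Anal. Appl. {\bf 5} (1971), 156--157.

\bibitem{GN} R. C. Gunning and R. Narasimhan, {\it Immersion of open Riemann
surfaces}, Math. Ann. {\bf 174} (1967), 103--108.

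\bibitem{K} B. K\"ock, {\it Belyi's theorem revisited}, Beitr\"age Algebra Geom.
{\bf 45} (2004), 253--265.

\bibitem{L} H. Lindel, {\it On the Bass--Quillen conjecture concerning projective
modules over polynomial rings}, Invent. Math. {\bf 65} (1981), 319--323.

\bibitem{NX} S. Nollet and F. Xavier, {\it Holomorphic injectivity and the Hopf
map}, Geom. Funct. Anal. {\bf 14} (2004), 1339--1351; arXiv:math/0501196.

\bibitem{Sp} D. Speyer, {\it The geometry and structure of Gallagher's
counterexamples to the Jacobian conjecture}, July 23, 2026.

\bibitem{S} A. A. Suslin, {\it A cancellation theorem for projective modules over
algebras}, Dokl. Akad. Nauk SSSR {\bf 236} (1977), 808--811.

\bibitem{ST} R. G. Swan and J. Towber, {\it A class of projective modules which are
nearly free}, J. Algebra {\bf 36} (1975), 427--434.

\bibitem{W} J. Winkelmann, {\it On automorphisms of complements of analytic subsets
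in $\C^n$}, Math. Z. {\bf 204} (1990), 117--127.

\bibitem{X} F. Xavier, {\it Conformal geometry, Euler numbers, and global
invertibility in higher dimensions}, arXiv:2002.12884.

\bibitem{Stein} {\it Equidimensional holomorphic immersions of parallelizable Stein
manifolds}, preprint, arXiv:2612.21676.

\end{thebibliography}

\end{document}
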